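\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Hck}{\mathrm{Hck}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Sat}{\mathrm{Sat}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Div}{\mathrm{Div}^1}
\newcommand{\SC}{\mathrm{sc}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\der}{\mathrm{der}}
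\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\DD}{\mathbb D}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Weil}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\He}{\mathsf H}
\newcommand{\EL}{{}^{\mathsf L}}

\begin{document}

\title{The L-parameter of a genuine representation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F70; 11S37; 14D24; 22E50.}

\begin{abstract}
We attach a semisimple parameter, valued in Weissman's L-group, to every irreducible genuine representation of a Brylinski--Deligne cover of a split reductive group over a $p$-adic field. There is no restriction on $p$ or on the degree of the cover, and $p$ may divide the degree. The parameters come from excursion operators on twisted sheaves on the stack of bundles on the Fargues--Fontaine curve. They are compatible with tori, twisting, central characters, well-aligned isogenies and parabolic induction. The main step is a geometric Satake equivalence for covers in mixed characteristic. An appendix collects the facts about gerbes on analytic spaces that we need.
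\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $F$ be a finite extension of $\QQ_p$ containing all $n$th roots of unity, with residue field $\FF_q$. Let $G$ be a split connected reductive group over $F$. An extension of $G$ by $\mathbf K_2$, as in \cite{BD}, yields a cover $\mu_n\hookrightarrow\tilde G\twoheadrightarrow G(F)$. Fix a prime $\ell\nmid pn$, a square root of $q$ in $\Ql$, and an injective character $\epsilon\colon\mu_n\to\Ql^\times$. Representations of $\tilde G$ are smooth, $\epsilon$-genuine and defined over $\Ql$. Choosing an isomorphism $\Ql\cong\mathbb C$ gives the corresponding statements for complex representations.

Weissman \cite{W1,W2} defined an L-group $\EL\tilde G$ and proposed that it should parameterize the irreducible representations of $\tilde G$. We construct this parameterization in its semisimple form. Call an irreducible representation \emph{bounded} if the central character of its supercuspidal support takes values in $\overline\ZZ_\ell^\times$.

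\begin{thmx}\label{A}
Each irreducible representation $\pi$ of $\tilde G$ has a semisimple parameter $\varphi_\pi\colon\Weil_F\to\EL\tilde G$, defined up to $\tilde G^\vee$-conjugacy, such that the following hold.
\begin{enumerate}
\item If $\pi$ is bounded, the excursion operators act on $\pi$ through $\varphi_\pi$, by formula \eqref{exc}.
\item If $\xi$ is a smooth character of $(G/G_\der)(F)$, then $\varphi_{\pi\otimes\xi}=\varphi_\xi\varphi_\pi$.
\item If $\pi$ is a subquotient of the normalized parabolic induction of an irreducible representation $\sigma$ of a standard Levi subgroup $\tilde M$, then $\varphi_\pi$ is the composite of $\varphi_\sigma$ with $\EL\tilde M\hookrightarrow\EL\tilde G$.
\item If $G$ is a torus, then $\varphi_\pi$ is the parameter of \cite{W2,GG}.
\item Let $\iota\colon G_1\to G$ be a well-aligned homomorphism of split groups. Suppose that $G_1$ is a torus, or that $\iota$ induces an isomorphism of adjoint groups. If $\pi_1\subset\iota^*\pi$ is irreducible, then $\varphi_{\pi_1}=\EL\iota\circ\varphi_\pi$.
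\end{enumerate}
Properties (1)--(3), for $\tilde G$ and its Levi subgroups, determine the parameters.
\end{thmx}

In particular, every L-representation $r$ of $\EL\tilde G$ gives local factors $\gamma(s,r\circ\varphi_\pi,\psi)$, defined for all $\pi$ and multiplicative under induction. The geometric input is the following theorem.

\begin{thmx}\label{B}
The category of twisted perverse sheaves on the local Hecke stack of $G$ over $\Div$, with the fusion product and the sign convention of \S\ref{signs}, is equivalent as a tensor category to $\Rep(\EL\tilde G)$. Constant terms correspond to restriction to Levi subgroups.
\end{thmx}

For $n=1$, these are theorems of Fargues and Scholze \cite{FS}, and we follow their strategy. For nonlinear covers of $p$-adic groups, parameters were known for particular groups or particular representations. These include tori and unramified representations \cite{W2,GG,SZ}, the metaplectic double cover of $Sp_{2r}$ \cite{GS}, the cases reached by the metaplectic correspondence for $GL_r$ \cite{FK}, and depth-zero supercuspidal packets of tame covers \cite{LZ}. Over function fields, general parameterizations come from shtukas \cite{La,GeL,Z2}. They rest on the twisted Satake equivalence in equal characteristic \cite{FL,Re,GaL,Z2}.

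The gerbe on $\Bun_G$ that we use is described by Zhao in the introduction of \cite{Z1}. He announces there a project with Gaisin, Imai and Koshikawa to extend \cite{FS} to covers. We know of no available account of that work.

We treat only split groups. We do not construct a monodromy operator, describe the image or the fibres of $\pi\mapsto\varphi_\pi$, or prove independence of $\ell$.

\subsection*{Principles}

Three choices allow a uniform treatment of all degrees $n$.
\begin{enumerate}
\item When $p\mid n$, the usual purity theorems for diamonds do not apply to $\mu_n$. We therefore define the \emph{local} gerbe by integrating over the \emph{whole} Fargues--Fontaine curve.
\item The proof of the Satake equivalence in \cite{FS} degenerates to the Witt vector Grassmannian, where our gerbe is not defined if $p\mid n$. We stay in characteristic zero. Exactness comes from the galleries of \cite{GLi}. Semisimplicity comes from a Tannakian argument, a variant of one of Gaitsgory which is based on \cite{FGV} and sketched in \cite[\S C.4]{Z2}.
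\item We never compute the two twists in Weissman's L-group. They are forced by the Weyl symmetry of the principal series of an auxiliary cover.
\end{enumerate}

\section*{Notation}
\begin{description}
\item[$C$, $k$] The completion of $\bar F$ and its residue field. All v-stacks are over $k$.
\item[$\Gamma$, $\Weil$] The Galois and Weil groups of $F$, with reciprocity map $\rec\colon\Weil\to F^\times$.
\item[$X_S$] The Fargues--Fontaine curve of $F$ over a perfectoid space $S$.
\item[$\Div$] The sheaf of degree one divisors on the curve; $\Div=\Spd C/\underline{\Weil}$.
\item[$\Sigma$] Either $\Div$ or $\Spd C$.
\item[$\Lambda$, $\kappa$] The integers and the residue field of a finite extension of $\QQ_\ell$ containing $\sqrt q$ and $\epsilon(\mu_n)$. We enlarge $\Lambda$ freely.
\item[$D(Z,\cG)$] The category of $\Lambda$-complexes on $Z$ twisted by a gerbe $\cG$ (Appendix \ref{app}).
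\item[$\Rep$] Finite-dimensional representations, algebraic on dual groups and continuous on $\Gamma$.
\end{description}

\section{Covering groups}

\subsection{Covers}

Fix a Borel subgroup $B=TU$ of $G$. Let $Y$ be the cocharacter lattice of $T$, let $Y^\SC$ be the coroot lattice, and let $2\rho$ be the sum of the positive roots. The extension by $\mathbf K_2$ determines a Weyl-invariant quadratic form $Q$ on $Y$. Its bilinear form $b(y,y')=Q(y+y')-Q(y)-Q(y')$ satisfies $b(\alpha^\vee,y)=Q(\alpha^\vee)\langle\alpha,y\rangle$. Put
$$Y_{Q,n}=\{y: b(y,Y)\subset n\ZZ\},\quad n_\alpha=\frac n{\gcd(n,Q(\alpha^\vee))},\quad\tilde\alpha^\vee=n_\alpha\alpha^\vee,\quad\tilde\alpha=\frac{\alpha}{n_\alpha}.$$
The dual group $\tilde G^\vee\supset\tilde T^\vee$ has character lattice $Y_{Q,n}$, roots $\tilde\alpha^\vee$ and coroots $\tilde\alpha$. Its root lattice is written $Y_{Q,n}^\SC$.

A homomorphism $\iota\colon G_1\to G$ respecting Borel pairs is \emph{well-aligned} if it has central kernel and normal image and maps $(Y_1)_{Q,n}$ into $Y_{Q,n}$. Here $G_1$ carries the pulled-back cover.

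We use the \'etale realization of the extension by $\mathbf K_2$; see \cite{De} and \cite[\S2]{Z1}. It is a pointed morphism of \'etale stacks over $F$,
$$c\colon BG\to B^4\mu_n^{\otimes2},$$
compatible with pullback in $G$, with the following properties.
\begin{itemize}
\item[(C1)] Evaluate the loop map $G\to B^3\mu_n^{\otimes2}$ on $F$, and use $H^3(F,\mu_n^{\otimes2})=0$ and $H^2(F,\mu_n^{\otimes2})\cong\mu_n$. The resulting extension of $G(F)$ by $\mu_n$ is $\tilde G$.
\item[(C2)] If $Q=\sum x_ix_i'$ with $x_i,x_i'$ characters of $T$, then $c|_{BT}\cong\pm\sum c_1(x_i)\cup c_1(x_i')$.
\end{itemize}
We also use the Bernstein--Zelevinsky theory of induction and supercuspidal support, which holds for covers \cite{KS}.

\subsection{The L-group}\label{Lgroup}

The cover splits uniquely over unipotent subgroups. Using these lifts and a pinning, put
$$w_\alpha(u)=x_\alpha(u)x_{-\alpha}(-u^{-1})x_\alpha(u),\qquad h_\alpha(u)=w_\alpha(u)w_\alpha(1)^{-1}.$$
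For $\tilde t\in\tilde T$ lying over $t$, we have $\tilde t^{-1}w_\alpha(1)\tilde t=w_\alpha(\alpha(t)^{-1})$. Equivalently,
\begin{equation}\label{weyl}
w_\alpha(1)\,\tilde t\,w_\alpha(1)^{-1}=\tilde t\,h_\alpha(\alpha(t)^{-1}).
\end{equation}
The center $Z(\tilde T)$ is the preimage of the image of $Y_{Q,n}\otimes F^\times$ in $T(F)$. Each genuine character $\chi$ of $Z(\tilde T)$ is the central character of exactly one irreducible representation $\pi_\chi$ of $\tilde T$. The function $\chi_\alpha(a)=\chi(h_\alpha(a^{n_\alpha}))$ is a character of $F^\times$.

We take the L-group in its published normalization \cite{W2}, which differs from that of \cite{W1} by a sign at some simple roots. For split groups it has an explicit description \cite{GG,Gao,W3}, of which we need the following part.

The group $\EL\tilde G$ is generated by $\tilde G^\vee$ and $\EL\tilde T$, and $\EL\tilde T$ is a central extension of $\Gamma$ by $\tilde T^\vee$. Each $\chi$ has a parameter $\varphi_\chi\colon\Weil\to\EL\tilde T$, functorial for well-aligned homomorphisms of tori. For a character $\xi$ of $Y_{Q,n}\otimes F^\times$, define $\varphi_\xi\colon\Weil\to\tilde T^\vee$ by $y(\varphi_\xi(w))=\xi(y\otimes\rec w)$. Characters of $T(F)$ or of $(G/G_\der)(F)$ give such $\xi$ by pullback. Then:
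\begin{itemize}
\item[(L1)] $\varphi_{\chi\xi}=\varphi_\xi\varphi_\chi$;
\item[(L2)] for $\alpha$ simple, $\varphi_\chi(w)$ acts on the root space of $\tilde\alpha^\vee$ by $\chi_\alpha(\rec w)$.
\end{itemize}

Fix a genuine character $\chi_0$ of finite order. Its parameter extends to $\Gamma$ and gives a presentation
\begin{equation}\label{pres}
\EL\tilde G=\tilde G^\vee\rtimes_{\theta_0}\Gamma,\qquad\theta_0\colon\Gamma\to\tilde T^\vee_\ad,\qquad\tilde\alpha^\vee\circ\theta_0=\chi_{0,\alpha}\circ\rec .
\end{equation}
Thus $\EL\tilde G=H_+\times_{\tilde T^\vee_\ad}\Gamma$, where $H_+=\tilde G^\vee\rtimes\tilde T^\vee_\ad$. The group $H_+$ is connected reductive, and is generated by $\tilde G^\vee$ and its own center. A continuous section $\Weil\to\EL\tilde G$ is a \emph{semisimple parameter} if its image in $H_+$ has reductive Zariski closure.

Inverting $\rec$ inverts $\theta_0$ and every $\varphi_\xi$, and the Chevalley involution identifies the two presentations. So we may choose either normalization of $\rec$. We choose it in \S\ref{twisting}.

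\subsection{An auxiliary cover}

Let $G_+=G_\SC\rtimes T_\ad$. Its cocharacter lattice is $Y_+=Y^\SC\oplus Y_\ad$, and its roots are $(x,z)\mapsto\langle\alpha,x+z\rangle$. Let $\varpi_\alpha\in Y_\ad$ be the fundamental coweights.

\begin{lemma}\label{plus}
There is an extension of $G_+$ by $\mathbf K_2$ whose pullback to $G_\SC$ agrees with the pullback of the given extension of $G$, and for which
$$(Y_+)_{Q,n}=Y^\SC_{Q,n}\oplus\bigoplus_{\alpha\text{ simple}}\ZZ\,n_\alpha\varpi_\alpha.$$
\end{lemma}

\begin{proof}
Extend $Q|_{Y^\SC}$ rationally to $Y_\ad$, and put
$$Q_+(x,z)=Q(x+z)-Q(z)=Q(x)+b(x,z).$$
The first expression is Weyl-invariant and the second is integral. The derived group of $G_+$ is simply connected, so $Q_+$ comes from an extension by $\mathbf K_2$. Extensions of $G_\SC$ are classified by their quadratic forms \cite{BD}, so the two pullbacks agree. Finally, $(x,z)$ lies in $(Y_+)_{Q,n}$ exactly when $b(x,Y_\ad)\subset n\ZZ$ and $b(x+z,Y^\SC)\subset n\ZZ$. The first condition says that $x\in Y^\SC_{Q,n}$. Given this, the second says that $n_\alpha\mid\langle\alpha,z\rangle$ for all simple $\alpha$.
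\end{proof}

We will use three consequences. The lattice $(Y_+)_{Q,n}$ meets $Y^\SC$ in $Y^\SC_{Q,n}$. Each simple $\tilde\alpha$ maps it onto $\ZZ$. It contains $\lambda_+=(0,\lambda_\ad)$ for every $\lambda\in Y_{Q,n}$.

\section{The gerbes associated to a cover}

In this section $S$ is a strictly totally disconnected perfectoid space over $k$. These spaces form a basis of the v-topology, so it suffices to define gerbes on them, naturally in $S$.

\subsection{The trace}

\begin{lemma}\label{trace}
Pullback gives $C^0(|S|,\ZZ)\otimes R\Gamma(F,\ZZ/n)\cong R\Gamma(X_S,\ZZ/n)$.
\end{lemma}

\begin{proof}
By Hochschild--Serre and d\'evissage, it suffices to show that $X'=X_S\times_FC$ satisfies $R\Gamma(X',\FF_r)=C^0(|S|,\FF_r)$ for every prime $r$. Write $C^\flat$ as the completed algebraic closure of $K=\FF_q(\!(t)\!)$. The tilt of $X'$ is $(S\times_{\FF_q}\operatorname{Spa}C^\flat)/\mathrm{Fr}_S$. This is the base change to $C^\flat$ of the curve $X_{S,K}$ attached to the local field $K$.

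Suppose $r\ne p$. Then $X'$ is the limit of the spatial diamonds $(S\times_{\FF_q}\Spd K')/\mathrm{Fr}_S$, for $K'/K$ finite separable. Each is the quotient of a punctured open disc over $S$ by $\mathrm{Fr}_S^f$, where $f$ is the residue degree of $K'$. Its cohomology is assembled from the groups $H^i(f\ZZ,C^0(|S|,\FF_r(-j)))$ with $0\le i,j\le1$. Ramified extensions of $K'$ kill the terms with $j=1$, and unramified extensions kill those with $i=1$.

Suppose $r=p$. By \cite[Proposition II.2.5]{FS}, $R\Gamma(X_{S,K},\mathcal O)=C^0(|S|,K)$. This cohomology is computed by a two-term complex of $K$-Banach spaces, and $\widehat\otimes_KC^\flat$ preserves exact sequences of Banach spaces. Hence $R\Gamma(X'^\flat,\mathcal O)=C^0(|S|,C^\flat)$. The Artin--Schreier sequence finishes the proof.
\end{proof}

For a scheme or adic space $V$ over $F$, put $\cC(V)=R\Gamma(V,\mu_n^{\otimes2})[4]$. A $G$-bundle $\cE$ on $V$ gives a point $c(\cE)$ of the space underlying $\cC(V)$. By Lemma \ref{trace}, projection to the top cohomology group is a natural map
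$$\tr\colon\cC(X_S)\to C^0(|S|,\mu_n)[2]=R\Gamma(S,\mu_n)[2].$$
Points of the target are $\mu_n$-gerbes on $S$. Thus $\cE\mapsto\tr c(\cE)$ defines a gerbe $\cG$ on $\Bun_G$.

\subsection{The gerbe on the Hecke stack}

Let $I$ be a finite set. A map $S\to\Sigma^I$ gives a divisor $D$, the sum of the \emph{legs}. Let $\DD=\Spec B_D^+$ be the spectrum of the completed ring along $D$, and let $\DD^\circ=\DD\smallsetminus D$. The local Hecke stack $\Hck_{G,\Sigma^I}$ classifies $G$-bundles $\cE_0,\cE_1$ on $\DD$ with an isomorphism over $\DD^\circ$. On both the local and the global Hecke stack, $h_i$ denotes the map which remembers $\cE_i$. The fibre of $h_0$ is the affine Grassmannian $\Gr_G$.

Let $X$ be the schematic curve over $S$. It has the same $G$-bundles as $X_S$, and the same completion along $D$ \cite[\S\S II.2, III.3]{FS}. Write $\cC_D$ for cohomology with supports in $D$. For torsion coefficients on schemes, cohomology with supports is unchanged by completion along the support \cite[\S6.6]{Fu}, \cite[\S6]{BM}. So we obtain
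\begin{equation}\label{loctrace}
\cC_D(\DD)\cong\cC_D(X)\to\cC(X)\to\cC(X_S)\xrightarrow{\tr}R\Gamma(S,\mu_n)[2].
\end{equation}
For a point of the local Hecke stack, $c(\cE_0)-c(\cE_1)$ is trivialized over $\DD^\circ$. It is therefore a point of $\cC_D(\DD)$. Its image under \eqref{loctrace} defines a gerbe on $\Hck_{G,\Sigma^I}$, which we also call $\cG$.

\begin{proposition}\label{gerbe}
\leavevmode
\begin{enumerate}
\item The local gerbe is multiplicative under composition of modifications. It is compatible with enlarging $D$, and additive over disjoint unions of divisors. Its pullback to the global Hecke stack is $h_0^*\cG-h_1^*\cG$. These identifications are coherent with one another.
\item The gerbes commute with pullback along homomorphisms of groups. If $P$ is a standard parabolic with Levi subgroup $M$, then the gerbes of $G$ and of $M$ have the same pullback to $\Bun_P$ and to $\Hck_P$.
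\end{enumerate}
\end{proposition}

\begin{proof}
The local and global Hecke groupoids are the \v Cech nerves of $BG(\DD)\to BG(\DD^\circ)$ and $BG(X)\to BG(X\smallsetminus D)$. The morphism $c$ sends them to the \v Cech nerves of $\cC(\DD)\to\cC(\DD^\circ)$ and $\cC(X)\to\cC(X\smallsetminus D)$. Taking differences sends the \v Cech nerve of a map of complexes to the bar construction of its fibre. Here both fibres are $\cC_D(X)$. The map \eqref{loctrace} is a map of complexes, natural in $S$ and $D$, and $\cC_{D\sqcup D'}=\cC_D\oplus\cC_{D'}$. This proves (1), including the coherences.

The first claim of (2) is clear. The fibres of $BM\to BP$ are affine spaces in characteristic zero, so this map is an isomorphism on cohomology. Hence $c|_{BP}$ is canonically the pullback of $c|_{BM}$.
\end{proof}

\subsection{Tori}

\begin{lemma}\label{torus}
Take one leg, and consider the component of $\Hck_T$ where $\cE_1=\cE_0(-\lambda D)$. Up to an automorphism of $\mu_n$, its gerbe is the gerbe of $n$th roots of the line bundle
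$$\bigl(b(\lambda,\cE_0)\otimes\mathcal O(-Q(\lambda)D)\bigr)\big|_D.$$
Here $b(\lambda,\cE_0)$ is the pushout of $\cE_0$ along the character $b(\lambda,\cdot)$.
\end{lemma}

\begin{proof}
Let $[D]\in R\Gamma_D(\DD,\mu_n)[2]$ be the class of $\mathcal O(D)$ with its trivialization over $\DD^\circ$. By (C2) and bilinearity, $\pm(c(\cE_0)-c(\cE_1))$ is a sum of terms
$$xx'-(x-a[D])(x'-a'[D])=[D]\cup(a'x+ax'-aa'[D]),$$
where $x=c_1(x_i(\cE_0))$ and $a=\langle x_i,\lambda\rangle$, and similarly for $x',a'$. The sum is the cup product of $[D]$ with the first Chern class of the stated line bundle.

Every \'etale cover of the affine scheme $D$ splits, since it splits over the perfectoid space $D$. As $B_D^+$ is henselian along $D$, we get $R\Gamma(\DD,\mu_n)=R\Gamma(S,\mu_n)$, in degree zero. It remains to show that $\tr([D]\cup\cdot)$ is an automorphism of this group. We may take $S$ to be a geometric point. Then $\mathrm{Pic}(X_S)/n=\ZZ/n$ is generated by $\mathcal O(D)$ and injects into $H^2(X_S,\mu_n)\cong\ZZ/n$. So $[D]$ maps to a generator.
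\end{proof}

\begin{remark}
If $\lambda\in Y_{Q,n}$, then $n\mid2Q(\lambda)$. The gerbe is then either trivial or induced from the gerbe of square roots of the normal bundle of $D$. This is the analogue of the gerbe of theta characteristics, which accounts for the metaGalois group over function fields \cite{Z1}.
\end{remark}

\subsection{Recovering the cover}

\begin{lemma}\label{points}
The gerbe $\cG$ is trivial at every point $\Spd k\to\Bun_G$ given by a $G$-isocrystal. Over the trivial stratum $\Bun_G^1=[*/\underline{G(F)}]$, it is $[*/\underline{\tilde G}]$.
\end{lemma}

\begin{proof}
The bundle attached to an isocrystal is pulled back from $[\Spec\breve F/\mathrm{Fr}^\ZZ]$. This stack has cohomological dimension $2$, so $c$ vanishes on it. This proves the first claim.

Over $\Bun_G^1$, the gerbe therefore comes from a central extension of the v-sheaf $\underline{G(F)}$ by $\mu_n$. Over a compact open subset of $G(F)$, the underlying torsor becomes trivial on $\Spd C$. The trivialization descends, since $\Spd C\times\Spd C$ is connected. So the extension is a topological one. By Lemma \ref{trace} and (C1), it is isomorphic to $\tilde G$ as an abstract extension.

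This isomorphism is continuous. Indeed, both extensions split over a small open subgroup, and a homomorphism from that subgroup to $\mu_n$ kills the $n$th powers, which contain a neighborhood of $1$.
\end{proof}

By \cite[Theorem V.1.1]{FS}, twisted sheaves of $\Lambda/\ell^m$-modules on $\Bun_G^1$ are thus genuine smooth representations of $\tilde G$.

\section{The Satake category}

We use the geometry of $\Gr_G$ from \cite[\S\S VI.1--VI.5]{FS}. Write $t^\lambda$ for the point attached to $\lambda\in Y$, $\Gr^\lambda$ for its $L^+G$-orbit, and $S_\lambda$ for its $LU$-orbit. Write $j_\lambda$ for the inclusion of the corresponding stratum of $\Hck_{G,\Sigma}$. All complexes on Hecke stacks have bounded support.

Over $\Spd C$, the cell $\Gr^\lambda$ is a tower of affine space bundles over a flag variety. Iwahori orbits are such towers over a point, and $S_\nu$ is an increasing union of such towers. By Lemma \ref{lines}, none of these spaces has a nontrivial $\mu_n$-torsor. So on each of them, any two trivializations of a gerbe are isomorphic.

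\subsection{Schubert cells}

\begin{lemma}\label{cells}
If $\lambda\notin Y_{Q,n}$, the stratum of $\lambda$ carries no nonzero twisted complex. If $\lambda\in Y_{Q,n}$, the gerbe on the stratum is pulled back from $\Sigma$, and restriction to $t^\lambda$ is an equivalence on twisted local systems.
\end{lemma}

\begin{proof}
The stratum is the classifying stack of $J=L^+G\cap t^\lambda L^+Gt^{-\lambda}$, a group with connected geometric fibres. The gerbe gives a central extension of $J$ by $\mu_n$. By Lemma \ref{torus}, its restriction to $L^+T$ is the Kummer extension of the character $b(\lambda,\cdot)$, up to an automorphism of $\mu_n$. If $\lambda\notin Y_{Q,n}$, the neutral component of this extension contains some $\zeta\ne1$ of $\mu_n$. Then $\zeta$ acts on the cohomology of a stalk both trivially and by $\epsilon(\zeta)$. Since $\ell\nmid n$, the stalk vanishes.

Let $\lambda\in Y_{Q,n}$. It suffices to split the extension. A splitting is unique by connectedness, so we may work over $\Spd C$. The group $J$ is an extension of a Levi subgroup $M$ of $G_C$ by a connected pro-unipotent group $R$. The preimage of the big cell of $M$ is the product of $L^+T$ and the groups $J\cap LU_\alpha$. The extension splits over $L^+T$ because $b(\lambda,\cdot)$ is divisible by $n$. It splits over $J\cap LU_\alpha$ by Proposition \ref{gerbe}(2), applied to a Borel subgroup containing $TU_\alpha$. So the underlying torsor is trivial over the preimage of the big cell.

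In particular the torsor is trivial over $R$. By connectedness, its section through the identity is a homomorphism with normal image. So the extension descends to $M$. There it is a finite \'etale cover of a smooth rigid variety, trivial over a dense Zariski open subset. It is therefore trivial, and its section through the identity is a splitting.
\end{proof}

\subsection{Weights}

Let $P$ be a standard parabolic with Levi subgroup $M$. Restrict a twisted complex $A$ to $L^+P\backslash\Gr_P$, and take its direct image with compact supports on $L^+P\backslash\Gr_M$. This makes sense by Proposition \ref{gerbe}(2). Equivariance under a pro-unipotent group acting trivially is no extra structure \cite[Lemma VI.4.1]{FS}. So the result descends to a twisted complex $\CT'_P(A)$ on $\Hck_M$. This works for any number of legs, and it is transitive in $P$.

For one leg, over $\Spd C$, put
$$\omega_\nu(A)=R\Gamma_c(S_\nu,A)[\langle2\rho,\nu\rangle].$$
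Call $\nu$ a \emph{weight} of $A$ if $\omega_\nu(A)\ne0$. These complexes are shifted stalks of $\CT'_B(A)$. So Lemma \ref{cells} for $T$ shows that the weights of an equivariant complex lie in $Y_{Q,n}$.

\begin{proposition}\label{gallery}
Work over $\Spd C$, with coefficients $\Lambda$ or $\kappa$. Let $j\colon O\to\Gr_G$ be an Iwahori orbit of dimension $r$ in $\Gr^\lambda$, with $\lambda$ dominant. Let $\cL$ be the twisted local system of rank one given by a trivialization of $\cG|_O$. Then:
\begin{enumerate}
\item $j_!\cL$ is universally locally acyclic (ULA);
\item $R\Gamma_c(S_\nu,j_!\cL)$ is perfect and lies in degrees $\le\langle2\rho,\lambda+\nu\rangle$;
\item $R\Gamma_c(S_\nu,Rj_*\cL)$ is perfect and lies in degrees $\ge2r-\langle2\rho,\lambda-\nu\rangle$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a reduced expression for the shortest element of the extended affine Weyl group which represents $O$. It gives a Demazure tower $Z_r\to\dots\to Z_0=\Spd C$. Here $Z_i$ parameterizes galleries $(z_0,\dots,z_i)$ in the affine flag variety. Each map $Z_i\to Z_{i-1}$ is a $\mathbb P^1$-bundle, with the section $s_i=\{z_i=z_{i-1}\}$. The proper map $Z_r\to\Gr_G$ identifies the complement of these sections with $O$. So we may compute on $Z_r$.

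By Lemma \ref{lines}, the gerbe on $Z_r$ is a sum of gerbes $\sqrt[n]{\mathcal O(m_is_i)}$ pulled back from the $Z_i$. The $i$th summand is trivialized away from $s_i$. Let $\cK_{i,!}$ and $\cK_{i,*}$ be the two extensions to $Z_i$ of the resulting twisted local system. In a coordinate $u$ vanishing on $s_i$, the sheaf $\cK_{i,!}$ is the extension by zero of a Kummer sheaf $\cK$. It is a summand of the direct image, under $u\mapsto u^n$, of the extension by zero of the constant sheaf. So it is ULA over $Z_{i-1}$.

The extension of $\cL$ by zero to $Z_r$ is $\bigotimes\cK_{i,!}$. By (U2) of Appendix \ref{app}, it is ULA, and by (U1) we get (1). The duality formula in (U2), applied to $\cL^\vee$, shows that the derived direct image of $\cL$ on $Z_r$ is $\bigotimes\cK_{i,*}$.

Stratify $Z_r$ according to the sequence of $LU$-orbits containing $z_0,\dots,z_r$. The preimage of $S_\nu$ is a union of strata. Each fibre of $Z_i\to Z_{i-1}$ meets two orbits, one in a single point $\infty$ and the other in the complement. Its stabilizer in $LU$ acts on it through the translations. So over a stratum of $Z_{i-1}$, the bundle has structure group $\mathbb G_a$ and a section $\infty$. The section $s_i$ either equals $\infty$, or is disjoint from $\infty$ and trivializes the bundle.

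Thus there are four kinds of step from a stratum of $Z_{i-1}$ to a stratum of $Z_i$. In each, $\mathcal O(s_i)$ has an evident trivialization on the new stratum; in case D, use that translations act trivially on the tangent line at $\infty$. With this trivialization, the direct images with compact supports of $\cK_{i,!}$ and $\cK_{i,*}$ are constant perfect complexes, as follows.
$$\begin{array}{c|c|c|c|c}
&\text{section}&\text{fibre}&\cK_{i,!}&\cK_{i,*}\\\hline
\mathrm A&s_i=\infty&\mathbb A^1&\text{degree }2&\text{degree }2\\
\mathrm B&s_i\ne\infty&\infty&\text{degree }0&\text{degree }0\\
\mathrm C&s_i\ne\infty&\mathbb A^1&R\Gamma_c(\Gm,\cK)&0\\
\mathrm D&s_i=\infty&\infty&0&R\Gamma(\Gm,\cK)
\end{array}$$
All their cohomology modules are free, because $\ell\nmid n$. A stratum is a tower of $\mathbb A^1$-bundles, so the trivialization of $\cG$ just used is isomorphic to the one coming from $S_\nu$. By the projection formula, the contribution of a stratum is the tensor product of the contributions of its steps.

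Let $r_{\mathrm A},\dots,r_{\mathrm D}$ count the steps of each kind. They depend only on the sequence of orbit labels. The same sequence defines a stratum for the complex affine Grassmannian. There, by \cite[Theorem 3.2]{MV}, $\Gr^\lambda$ meets the $LU$-orbit of $t^\nu$ in dimension at most $\langle\rho,\lambda+\nu\rangle$, and the $LU^-$-orbit in dimension at most $\langle\rho,\lambda-\nu\rangle$.

A stratum contributing to (2) has $r_{\mathrm D}=0$, and contributes in degrees $\le2(r_{\mathrm A}+r_{\mathrm C})$. Its complex counterpart meets $O$ in a nonempty variety of dimension $r_{\mathrm A}+r_{\mathrm C}$. This proves (2).

A stratum contributing to (3) has $r_{\mathrm C}=0$, and contributes in degrees $\ge2r_{\mathrm A}=2r-2(r_{\mathrm B}+r_{\mathrm D})$. Replacing $U$ by $U^-$, with the same labels, exchanges A with B and C with D. Hence $r_{\mathrm B}+r_{\mathrm D}\le\langle\rho,\lambda-\nu\rangle$. This proves (3).
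\end{proof}

Let $D_c(\Sigma)\subset D(\Hck_{G,\Sigma},\cG)$ consist of the complexes with perfect stalks.

\begin{corollary}\label{exact}
The objects of $D_c(\Sigma)$ are ULA for $h_0$, and their relative Verdier duals have perfect stalks. The category $D_c(\Sigma)$ has a perverse t-structure, for which $\bigoplus\omega_\nu$ is t-exact and conservative. If every $\omega_\nu(A)$ is perfect, then $A\in D_c(\Sigma)$.
\end{corollary}

\begin{proof}
Over $\Spd C$, Lemma \ref{cells} shows that $D_c$ is generated by the complexes $j_{\lambda!}\cL[d]$, where $\lambda\in Y_{Q,n}$ is dominant and $d=\langle2\rho,\lambda\rangle$. Filter such a complex by Iwahori orbits. By Proposition \ref{gallery}, it is ULA and its $\omega_\nu$ are perfect, in degrees $\le0$. The same holds for $-\cG$.

By duality, $Rj_{\lambda*}$ therefore commutes with base change, in particular with pullback to $\Gr_G$ over $\Spd C$. There $Rj_{\lambda*}\cL[d]$ is an iterated extension of the complexes $Rj_*\cL[2r-d]$, since $\Gr^\lambda$ and its Iwahori orbits are cohomologically smooth. So its $\omega_\nu$ are perfect, in degrees $\ge0$.

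Let $\lambda$ be maximal in the support of a complex $A$, and let $w_0$ be the longest Weyl element. Then $S_{w_0\lambda}$ meets the support in one point, so $\omega_{w_0\lambda}(A)$ is a shift of the stalk of $A$ on $\Gr^\lambda$. This proves conservativity. By induction on the support, it also proves the last assertion.

Hence $Rj_{\lambda*}\cL$ has perfect stalks. So duality preserves perfect stalks, and the t-structures on the strata, shifted by $d$, glue. The two degree estimates give t-exactness.
\end{proof}

Call $A\in D_c(\Sigma)$ \emph{flat} if $A\otimes^L\kappa$ is perverse. By Corollary \ref{exact},
\begin{equation}\label{flat}
A\text{ is flat}\iff\text{every }\omega_\nu(A)\text{ is a finite free module in degree }0.
\end{equation}
Take the perverse objects of $D_c(\Sigma)$, invert $\ell$, and let $\Lambda$ grow. The resulting $\Ql$-linear abelian category is the \emph{Satake category} $\Sat_G(\Sigma)$. Each of its objects has a flat representative.

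For a dominant $\lambda\in Y_{Q,n}$ and a twisted local system $\cN$ at $t^\lambda$, we have the usual maps
$$\Delta_\lambda(\cN)\twoheadrightarrow\IC_\lambda(\cN)\hookrightarrow\nabla_\lambda(\cN)$$
between the perverse $!$-, intermediate and $*$-extensions. Over $\Spd C$ we omit $\cN$ when it has rank one. The $\IC_\lambda$ are the simple objects of $\Sat_G(\Spd C)$.

\subsection{Convolution}

Proposition \ref{gerbe} makes $D(\Hck_{G,\Sigma^I},\cG)$ a monoidal category under convolution $*$. Put $d_P(\nu)=\langle2\rho-2\rho_M,\nu\rangle$. Its sum over the legs is a locally constant function on $\Hck_M$. Write $\CT'_P(A)_d$ for the summand on which this function equals $d$.

\begin{lemma}\label{filtration}
The complex $\CT'_P(A*A')$ has a finite filtration with graded pieces $\CT'_P(A)_d*\CT'_P(A')$.
\end{lemma}

\begin{proof}
It is a direct image from the stack of chains $\cE_0\dashrightarrow\cE_1\dashrightarrow\cE_2$ with matching $P$-reductions of $\cE_0$ and $\cE_2$. Stratify by the degree $d$ of the induced reduction of $\cE_1$ \cite[Proposition VI.3.1]{FS}. The disjoint union of the strata is the stack of chains of $P$-bundles. On each stratum, integrate first over the $P$-bundle $\cE_2$ and then over the $P$-bundle $\cE_1$, keeping their $M$-bundles fixed. Base change and the projection formula give the stated piece.
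\end{proof}

By \eqref{flat}, Lemma \ref{filtration} for $B$ shows that convolution preserves flatness. By \eqref{flat} and transitivity, so does $\CT'_P[d_P]$.

Flat objects have flat duals under convolution, by the argument of \cite[Proposition VI.8.2]{FS}. Namely, $A$ is ULA for $h_0$ and has proper support over both factors. So (U3) shows that $A*\cdot=h_{0!}(A\otimes h_1^*\cdot)$ has the right adjoint $h_{1!}(\mathbf DA\otimes h_0^*\cdot)$, where $\mathbf D$ is relative Verdier duality. This adjoint commutes with convolution on the right. Hence $A$ has the dual $\mathrm{sw}^*\mathbf DA$, where $\mathrm{sw}$ exchanges $\cE_0$ and $\cE_1$. Both $\mathbf D$ and $\mathrm{sw}^*$ negate the gerbe and preserve flatness. Their composite is an anti-equivalence, so $A$ has duals on both sides.

\subsection{Fusion}

For $A$ on $\Hck_{G,\Sigma}$ and $i\in I$, let $A^{(i)}$ be the same complex placed at the $i$th leg of $\Hck_{G,\Sigma^I}$. The functor $A\mapsto A^{(i)}$ is monoidal. Let $\cP_G^I$ consist of the iterated extensions of convolution products of objects $A^{(i)}$ with $A$ flat. It is stable under convolution and under both duals.

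\begin{proposition}\label{fusion}
Restriction to the open locus of pairwise distinct divisors is fully faithful on $\cP_G^I$.
\end{proposition}

\begin{proof}
By duality it suffices to treat $\Hom(N,\mathbf 1)$ for $N\in\cP_G^I$. We have $\mathbf 1=e_*\Lambda$, where $e$ is the unit section. Over a geometric point of $\Sigma^I$, a convolution product of objects $A^{(i)}$ is an exterior product of flat objects, one for each distinct divisor. Hence $e^*N$ lies in degrees $\le0$, and
$$\Hom(N,\mathbf 1)=\varprojlim_m\Hom\bigl(\mathcal H^0(e^*N/\ell^m),\Lambda/\ell^m\bigr).$$
Since $L^+G$ has connected fibres, the right side may be computed on $\Sigma^I$. The same formula holds over the open locus, with inclusion $j$. So it suffices to show that $j_*\Lambda/\ell^m=\Lambda/\ell^m$, for the underived direct image.

Over $(\Spd\breve F)^I$ the partial diagonals are cohomologically smooth of positive codimension. So $j_*j^*\cL=\cL$ for every local system $\cL$, as in the proof of \cite[Proposition VI.9.3]{FS}. This settles the case $\Sigma=\Div$.

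For $\Sigma=\Spd C$, we may check the claim after direct image along the profinite \'etale map to the locally connected diamond $(\Spd\breve F)^I$. There the constant sheaf becomes a filtered union of local systems. A section of such a union over a connected base lies in one member, so the previous case applies.
\end{proof}

Off the diagonal, $A^{(1)}*A'^{(2)}$ and $A'^{(2)}*A^{(1)}$ are both the exterior product of $A$ and $A'$. This isomorphism extends uniquely. Its restriction to the diagonal is a commutativity constraint for $*$. The required identities hold off the diagonals, hence everywhere. Thus $\Sat_G(\Sigma)$ is a rigid tensor category. For the same reason, the functors
\begin{equation}\label{legs}
(A_i)_{i\in I}\longmapsto\mathop{*}_{i\in I}A_i^{(i)}
\end{equation}
are monoidal and compatible with all maps of finite sets.

By Lemma \ref{filtration}, $\CT'_P[d_P]$ sends $\cP_G^I$ into $\cP_M^I$. So the K\"unneth isomorphisms off the diagonals extend uniquely. Thus $\CT'_P$ commutes with \eqref{legs} and is symmetric monoidal, compatibly with transitivity.

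Let $\xi$ be a $\Lambda^\times$-valued character of $(M/M_\der)(F)$. For $A\in\Sat_M(\Div)$, let $A\langle\xi\rangle$ be the twist of $A$ by the character $\xi\circ\nu\circ\rec$ on the component of $t^\nu$. With $\delta_P$ the modulus character, we define the \emph{constant term}
$$\CT_P=\CT'_P[d_P]\langle\delta_P^{1/2}\rangle\colon\Sat_G(\Sigma)\to\Sat_M(\Sigma).$$
It is exact and faithful, and it is transitive in $P$.

\section{The dual group}

\subsection{Signs}\label{signs}

For $y\in Y_{Q,n}$, the object of rank one at $t^y$ in $\Sat_T(\Spd C)$ is invertible. Its self-braiding is therefore $(-1)^{e(y)}$, for a homomorphism $e\colon Y_{Q,n}\to\ZZ/2$. We may compute $e(y)$ after pulling back along $y\colon\Gm\to T$. If $n\mid Q(y)$, then $y^*c$ is trivial by (C2), so $e(y)=0$. This applies to $y=\tilde\alpha^\vee$. Hence $e_G(y)=e(y)+\langle2\rho,y\rangle\in\ZZ/2$ vanishes on $Y_{Q,n}^\SC$.

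Say that the cover is \emph{linked} if the weights of each indecomposable object of $\Sat_G(\Spd C)$ lie in a single coset of $Y_{Q,n}^\SC$. In that case $e_G$ grades the Satake category, and we multiply the commutativity constraint by the Koszul sign of this grading.

Equivalently, we tensor each object with $\Pi^{e_G}$, where $\Pi$ is an odd line. We read the shift in $\CT_P$ as the tensor product with $(\Pi[1])^{d_P}$. Since $\Pi[1]$ has trivial self-braiding, constant terms between linked covers are then tensor functors. Covers of tori are linked, and the objects of rank one at a basis of $Y_{Q,n}$ give $\Sat_T(\Spd C)\cong\Rep(\tilde T^\vee)$.

\subsection{The root datum}

If the cover is linked, $\CT_B$ gives a fibre functor on $\Sat_G(\Spd C)$. Let $H$ be the Tannaka group. It receives a homomorphism from $\tilde T^\vee$. In characteristic zero the semisimple objects form a tensor subcategory. Let $H^{\mathrm{red}}$ be the corresponding quotient of $H$.

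\begin{lemma}\label{datum}
Suppose that the cover is linked. Then $H^{\mathrm{red}}$ is connected reductive, with maximal torus $\tilde T^\vee$. Its simple roots are $k_\alpha\tilde\alpha^\vee$ and its simple coroots are $\tilde\alpha/k_\alpha$, for positive integers $k_\alpha$.
\end{lemma}

\begin{proof}
We follow \cite[\S7]{MV}. All weights of $\IC_\lambda$ are $\le\lambda$. Each Weyl conjugate $w\lambda$ has multiplicity one, since $S_{w\lambda}$ meets the support in the tower of $\mathbb A^1$-bundles $L^+U\cdot t^{w\lambda}$. It follows that $\IC_{\lambda+\mu}$ occurs in $\IC_\lambda*\IC_\mu$. So the semisimple objects are generated by finitely many of them, and no nontrivial simple object generates a subcategory with finitely many simple objects. Thus $H^{\mathrm{red}}$ is connected reductive of finite type.

The weights generate $Y_{Q,n}$, so $\tilde T^\vee$ embeds in $H^{\mathrm{red}}$. The irreducible characters remain linearly independent on $\tilde T^\vee$, so this torus is maximal.

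Choose a Borel subgroup using a generic cocharacter close to the ray of $2\rho$. Then $\IC_\lambda$ has highest weight $\lambda$, so the dominant chambers of $H^{\mathrm{red}}$ and $G$ agree. Hence the simple coroots of $H^{\mathrm{red}}$ are positive multiples of the simple roots $\alpha$. The differences $\lambda-\nu$, for $\nu$ a weight of $\IC_\lambda$, span the cone generated by the simple $\alpha^\vee$. Hence the simple roots of $H^{\mathrm{red}}$ are positive multiples of these $\alpha^\vee$. They lie in $Y_{Q,n}^\SC$ because the cover is linked.
\end{proof}

\begin{thm}\label{geometric}
Every cover is linked, the maps $\Delta_\lambda\to\nabla_\lambda$ are isomorphisms, and $\Sat_G(\Spd C)\cong\Rep(\tilde G^\vee)$, compatibly with restriction to $\tilde T^\vee$.
\end{thm}

\begin{proof}
We first treat $G_+$. The weights of an object on one component of $\Gr_{G_+}$ differ by elements of $(Y_+)_{Q,n}\cap Y^\SC=Y_{Q,n}^\SC$. So its cover is linked. The coroot $\tilde\alpha/k_\alpha$ is integral on $(Y_+)_{Q,n}$, so $k_\alpha=1$ by Lemma \ref{plus}. Thus $H^{\mathrm{red}}=\tilde G_+^\vee$.

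A self-extension of $\IC_\mu$ has no subobject or quotient on the boundary of $\Gr^\mu$. It is therefore an intermediate extension, and it splits by Lemma \ref{cells}. By rigidity,
$$\Ext^1(\mathbf 1,\IC_\mu^\vee*\IC_\mu)=\Ext^1(\IC_\mu,\IC_\mu)=0.$$
Let $V$ be a simple object on the neutral component. Its weights lie in the root lattice of $H^{\mathrm{red}}$, so $0$ is a weight. For $\mu$ sufficiently dominant, the multiplicity of $\IC_\mu$ in $V*\IC_\mu$ is the dimension of the zero weight space of $V$. So $V$ is a summand of $\IC_\mu^\vee*\IC_\mu$, and $\Ext^1(\mathbf 1,V)=0$. This vanishing is obvious for $V$ on another component. By rigidity again, all extensions between simple objects split. So the category is semisimple, which forces $\Delta_\mu=\IC_\mu=\nabla_\mu$. This proves the theorem for $G_+$.

Now let $\lambda\in Y_{Q,n}$ be dominant. Translation by $t^{-\lambda}$ identifies the component of $t^\lambda$ in $\Gr_G$ with $\Gr_{G_\SC}$. By multiplicativity, translation changes the gerbe only by a gerbe on $\Spd C$, which is trivial. The same applies to $t^{\lambda_+}$ in $\Gr_{G_+}$. We obtain an isomorphism between the two components which matches the gerbes. It is $LG_\SC$-equivariant, because $\lambda$ and $\lambda_+$ have the same adjoint image. So it matches Schubert cells and semi-infinite orbits, the label $\lambda-x$ corresponding to $\lambda_+-x$ for $x\in Y^\SC$.

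By t-exactness, the map $\omega_\nu(\Delta_\lambda)\to\omega_\nu(\nabla_\lambda)$ is
$$H^0\omega_\nu(j_{\lambda!}\cL[d])\to H^0\omega_\nu(Rj_{\lambda*}\cL[d]).$$
It depends only on the data just matched. Hence $\Delta_\lambda\cong\nabla_\lambda$, and the weights of $\IC_\lambda$ are the translates of those of $\IC_{\lambda_+}$.

Let $A\in\Sat_G(\Sigma)$, for either $\Sigma$, and let $\lambda$ be maximal in its support. If $\cN$ is the restriction of $A$ to $t^\lambda$, the composite $\Delta_\lambda(\cN)\to A\to\nabla_\lambda(\cN)$ is an isomorphism. By induction,
\begin{equation}\label{decomp}
A\cong\bigoplus_\lambda\IC_\lambda(\cN_\lambda).
\end{equation}
So the cover is linked and $H=H^{\mathrm{red}}$. For regular $\lambda$, the weight $\lambda-\tilde\alpha^\vee$ occurs in $\IC_\lambda$. Hence $k_\alpha=1$.
\end{proof}

\subsection{The Galois action}

Local systems with a lattice on $\Div$ are representations of $\Gamma$. The gerbe at $t^y$ has a class in $H^2(\Weil,\mu_n)=H^2(\Gamma,\mu_n)$. By Tate's theorem $H^2(\Gamma,\QQ/\ZZ)=0$, so this gerbe carries a twisted local system of rank one. Choosing one for each element of a basis of $Y_{Q,n}$ gives a tensor equivalence
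$$\Sat_T(\Div)\cong\Rep(\tilde T^\vee\times\Gamma).$$
We call such an equivalence a \emph{framing}. Any framing can be twisted by a continuous homomorphism $\Gamma\to\tilde T^\vee$.

\begin{thm}\label{arithmetic}
For each framing there are a continuous homomorphism $\theta\colon\Gamma\to\tilde T^\vee_\ad$ and a tensor equivalence
$$\Sat_G(\Div)\cong\Rep(\tilde G^\vee\rtimes_\theta\Gamma),$$
under which $\CT_P$ is restriction to $\tilde M^\vee\rtimes_\theta\Gamma$.
\end{thm}

\begin{proof}
The framing and $\CT_B$ give an action of $\tilde T^\vee\times\Gamma$ on the fibre of each object. Theorem \ref{geometric} gives an action of $\tilde G^\vee$. Every object over $\Spd C$ comes from $\Div$. By \eqref{decomp}, the space of geometric morphisms between two objects is $\bigoplus\Hom_{\Ql}(\cN_\lambda,\cN'_\lambda)$, which is stable under conjugation by $\Gamma$.

So for $\gamma\in\Gamma$ and a point $g$ of $\tilde G^\vee$, the tensor automorphism $\gamma g\gamma^{-1}$ commutes with geometric morphisms. It is therefore a point of $\tilde G^\vee$. The resulting automorphism of $\tilde G^\vee$ fixes $\tilde T^\vee$ pointwise, so it is given by an element $\theta(\gamma)\in\tilde T^\vee_\ad$. For regular $\lambda$ and $\cN$ of rank one, $\tilde\alpha^\vee\circ\theta$ is the ratio of the characters of $\Gamma$ on the weight lines $\lambda$ and $\lambda-\tilde\alpha^\vee$ of $\IC_\lambda(\cN)$. Thus $\theta$ is continuous.

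We obtain a tensor functor to $\Rep(\tilde G^\vee\rtimes_\theta\Gamma)$. It is an equivalence, since it matches \eqref{decomp} with the decomposition into $\tilde G^\vee$-isotypic components. Finally, $\CT_P$ induces a homomorphism of groups which is the identity on $\tilde T^\vee\times\Gamma$. Such a homomorphism maps $\tilde M^\vee$ isomorphically onto the standard Levi subgroup with the same roots.
\end{proof}

\section{L-groups and parameters}

Fix a framing, and write $\EL H=\tilde G^\vee\rtimes_\theta\Gamma=H_+\times_{\tilde T^\vee_\ad}\Gamma$. We first construct parameters with values in $\EL H$. We then use them to identify $\EL H$ with $\EL\tilde G$.

\subsection{Excursion operators}

\begin{lemma}\label{descent}
Pullback $D(\Bun_G,\cG)\to D(\Bun_G\times\Spd C,\cG)$ is an equivalence.
\end{lemma}

\begin{proof}
We may work modulo $\ell^m$. For every small v-stack $Z$ over $k$, pullback from $Z$ to $Z\times\Spd C$ is fully faithful \cite[Theorem 19.5]{Sc}. Its image is therefore stable under extensions, and membership in it is v-local on $Z$. Apply this to the total space of $\cG$. We reduce to a quasicompact open substack, and then by excision to one Harder--Narasimhan stratum. By Lemma \ref{points}, the gerbe over that stratum is covered by $\Spd k$. Every complex on $\Spd C$ is constant, so it comes from $\Spd k$.
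\end{proof}

By Proposition \ref{gerbe}, the formula $\He_A(\cF)=h_{0!}(A\otimes h_1^*\cF)$ defines an action of $\cP^I_G$ on $D(\Bun_G\times\Sigma^I,\cG)$. By Lemma \ref{descent}, flat objects over $\Spd C$ act on $D(\Bun_G,\cG)$ itself.

Take $A_1,\dots,A_m\in\Sat_G(\Div)$ with flat representatives, and put $A=A_1^{(1)}*\dots*A_m^{(m)}$. Let $\cF\in D(\Bun_G,\cG)$. Over $(\Spd C)^m$, the complex $\He_A(\cF)$ is the pullback of $\He_{A_1}\cdots\He_{A_m}\cF$. By full faithfulness, its descent datum is an action of $\underline{\Weil}^m$ on the latter complex.

Let $x\colon\mathbf 1\to\bigotimes A_i$ and $x'\colon\bigotimes A_i\to\mathbf 1$ be $\tilde G^\vee$-invariant, and let $w\in\Weil^m$. The \emph{excursion operator} $\mathsf S(A_\bullet,x,x',w)\in\End(\cF)[1/\ell]$ is the composite
$$\cF\xrightarrow{x}\He_{A_1}\cdots\He_{A_m}\cF\xrightarrow{w}\He_{A_1}\cdots\He_{A_m}\cF\xrightarrow{x'}\cF.$$
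It is natural in $\cF$.

Call an admissible representation \emph{integral} if it has a stable $\Lambda$-form $L$ whose invariants under each compact open subgroup are finitely generated. The extensions by zero from $\Bun_G^1$ of the representations $L/\ell^m$ form an object $\cF_L$. If the representation is irreducible, Schur's lemma gives $\End(\cF_L)=\End(L)=\Lambda$. The excursion operators are then scalars. By naturality they do not depend on $L$.

\begin{proposition}\label{parameter}
Let $\pi$ be irreducible and integral. There is a semisimple parameter $\phi_\pi\colon\Weil\to\EL H$, unique up to conjugacy, such that on $\pi$
\begin{equation}\label{exc}
\mathsf S(A_\bullet,x,x',w)=x'\circ\bigl(\phi_\pi(w_1)\otimes\dots\otimes\phi_\pi(w_m)\bigr)\circ x
\end{equation}
for all $A_\bullet,x,x',w$.
\end{proposition}

\begin{proof}
The scalars are continuous in $w$. Indeed, scale $x$ and $x'$ to be integral. Modulo a power of $\ell$, the cohomology of $\He_A\cF_L$ on $\Bun_G^1$ is a smooth representation of $\Weil^m$. Evaluating on a primitive vector of $L$ shows that the reduction of the scalar is locally constant.

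Every representation of $H_+^I$ is a direct sum of exterior products. So Theorem \ref{arithmetic} and \eqref{legs} give monoidal functors from $\Rep(H_+^I)$ to $\Weil^I$-equivariant endofunctors of $D(\Bun_G,\cG)\otimes\Ql$. They are compatible with maps of finite sets. We now use V.~Lafforgue's construction \cite[\S\S10--11]{La}, in the form of \cite[\S VIII.4 and Proposition VIII.3.8]{FS}. It says that if the excursion operators of such a system act on an object by continuous scalar functions, then these functions come from a continuous semisimple homomorphism $\Weil\to H_+$, unique up to conjugacy.

An object supported on the unit section acts by tensoring with a representation of $\Gamma$. Applied to characters of $\tilde T^\vee_\ad$, this shows that the homomorphism lies over $\theta$. So it is a parameter in $\EL H$. Conjugacy under $H_+$ is the same as conjugacy under $\tilde G^\vee$.

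This proves \eqref{exc} for representations of $H_+$ and $H_+$-invariant $x,x'$. In general, by additivity, we may take each $A_i$ to be an irreducible representation of $H_+$ tensored with a representation of $\Gamma$. The representations of $\Gamma$ factor out of both sides. Then $H_+$ acts on the $\tilde G^\vee$-invariants of $\bigotimes A_i$ by a single character of $\tilde T^\vee_\ad$. We may move that character from $A_1$ into its representation of $\Gamma$, and we are in the case already proved.
\end{proof}

\subsection{Twisting}\label{twisting}

\begin{proposition}\label{twist}
Let $\pi$ be irreducible and integral, and let $\xi$ be a $\Lambda^\times$-valued smooth character of $(G/G_\der)(F)$. The excursion operators for $A_\bullet$ on $\pi\otimes\xi$ equal those for $A_\bullet\langle\xi\rangle$ on $\pi$. Hence $\phi_{\pi\otimes\xi}=\varphi_\xi\phi_\pi$.
\end{proposition}

\begin{proof}
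The character $\xi$ extends to a multiplicative local system of rank one on $\Bun_{G/G_\der}$. Let $\cL_\xi$ be its pullback to $\Bun_G$. By geometric local class field theory \cite[Proposition IX.6.5 and its proof]{FS}, on the component of $t^\nu$ we have
$$h_1^*\cL_\xi\cong h_0^*\cL_\xi\otimes(\xi\circ\nu\circ\rec),$$
compatibly with composition of modifications. This holds for one of the two normalizations of $\rec$, which is the one we choose. Now apply the projection formula to $\cF_L\otimes\cL_\xi$.
\end{proof}

\subsection{Well-aligned functoriality}

\begin{proposition}\label{aligned}
Let $\iota\colon G_1\to G$ be as in Theorem \ref{A}(5). There is a $\Rep(\Gamma)$-linear tensor functor $\iota_*\colon\Sat_{G_1}(\Div)\to\Sat_G(\Div)$ commuting with $\CT_B$. Let $\pi$ be irreducible and integral, and let $\pi_1\subset\iota^*\pi$ be irreducible. Then $\pi_1$ is integral, and the excursion operators for $A_\bullet$ on $\pi_1$ equal those for $\iota_*A_\bullet$ on $\pi$.
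\end{proposition}

\begin{proof}
The map $\Gr_{G_1}\to\Gr_G$ is a closed immersion on each component, and it carries $\Gr^\lambda$ onto $\Gr^{\iota\lambda}$. Since $\iota$ is well-aligned, direct image takes $\IC_\lambda(\cN)$ to the complex underlying $\IC_{\iota\lambda}(\cN)$. The $L^+G$-equivariant structure is unique by connectedness. With \eqref{decomp}, this defines $\iota_*$.

By proper base change, direct image commutes with $\CT_B$ and with convolution, for any number of legs. It respects the commutativity constraints for tori by Proposition \ref{fusion}. It respects them in general because $\CT_B$ is faithful.

Proper base change also gives $\iota^*\He_{\iota_*A}\cong\He_A\iota^*$, for any number of legs. If $L$ is a lattice in $\pi$ and $\Lambda$ is large, then $L_1=L\cap\pi_1$ is a lattice in $\pi_1$. There is a map $\cF_{L_1}\to\iota^*\cF_L$ which is injective on the trivial stratum. The claim follows from naturality.
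\end{proof}

\subsection{Parabolic subgroups}

The next proof uses the filtration on Hecke translates of geometric Eisenstein series; compare \cite{BG,Ha} for linear groups.

\begin{proposition}\label{induction}
Let $\sigma$ be an irreducible integral representation of $\tilde M$. Every irreducible subquotient $\pi$ of its normalized induction is integral, and $\phi_\pi$ is the composite of $\phi_\sigma$ with $\tilde M^\vee\rtimes_\theta\Gamma\hookrightarrow\EL H$.
\end{proposition}

\begin{proof}
Consider $\Bun_G\xleftarrow{\mathsf p}\Bun_P\xrightarrow{\mathsf q}\Bun_M$. The map $\mathsf p$ is representable in locally spatial diamonds, compactifiable, and locally of finite dimension, by \cite[Theorem IV.4.2]{FS} and its proof. So Proposition \ref{gerbe}(2) gives a functor $\mathrm{Eis}=\mathsf p_!\mathsf q^*$ on twisted complexes.

We have $\mathsf q^{-1}(\Bun_M^1)=[*/\underline{P(F)}]$. Hence $\mathrm{Eis}(\cF_L)=\cF_{\mathrm{Ind}\,L}$, with unnormalized induction. Take $L$ to be a lattice in $\sigma\otimes\delta_P^{1/2}$.

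The complex $\He_A\mathrm{Eis}(\cF)$ is a direct image from the stack of modifications $\cE_0\dashrightarrow\cE_1$ with a $P$-reduction of $\cE_1$. Stratify this stack by the relative degree $d$ of the induced reduction of $\cE_0$, as in Lemma \ref{filtration}. The disjoint union of the strata is the global Hecke stack of $P$. On each stratum, integrate over $\cE_1$ with its $M$-bundle fixed. We obtain a finite filtration with
$$\mathrm{gr}_d\,\He_A\mathrm{Eis}(\cF)\cong\mathrm{Eis}\bigl(\He_{\CT'_P(A)_d}\cF\bigr).$$
The filtration is natural in $A$ and commutes with base change in the legs. So all three arrows in an excursion operator respect it.

For $A=\mathbf 1$ the filtration is concentrated in $d=0$. Hence the excursion operator on $\mathrm{Eis}(\cF_L)$ equals its $\mathrm{gr}_0$. Since $\CT'_P$ commutes with \eqref{legs}, this is $\mathrm{Eis}$ applied to the excursion operator for $\CT'_P(A_\bullet)$ on $\cF_L$. The shifts $[d_P]$ add up to zero on $\mathrm{gr}_0$. So by Proposition \ref{twist}, the operator is the scalar by which the excursion operator for $\CT_P(A_\bullet)$ acts on $\sigma$.

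A suitable subquotient of $\mathrm{Ind}\,L$ is a lattice in $\pi$. By naturality, the same scalar acts on it. Theorem \ref{arithmetic} and \eqref{exc} finish the proof.
\end{proof}

\subsection{The L-group of the cover}

Apply Proposition \ref{parameter} to $\pi_{\chi_0}$. The $\tilde T^\vee$-component of its parameter is bounded, because each excursion operator is a bounded function of $w$. It therefore extends to $\Gamma$. Twisting the framing, we arrange that $\phi_{\pi_{\chi_0}}(w)=(1,w)$.

Identify $\tilde T^\vee\times\Gamma$ with $\EL\tilde T$ by \eqref{pres}. Every bounded $\chi$ is the twist of $\chi_0$ by a bounded character of $T(F)$. So Proposition \ref{twist} and (L1) give
\begin{equation}\label{tori}
\phi_{\pi_\chi}=\varphi_\chi\quad\text{for all bounded }\chi.
\end{equation}
In particular, the resulting equivalence $\Sat_T(\Div)\cong\Rep(\EL\tilde T)$ is independent of $\chi_0$.

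\begin{proposition}\label{theta}
For this framing, $\theta=\theta_0$.
\end{proposition}

\begin{proof}
Let $\alpha$ be simple. Let $R_\alpha$ be the character by which $\EL\tilde T\subset\EL H$ acts on the root space of $\tilde\alpha^\vee$. For bounded $\chi$, put
$$\eta(w)=R_\alpha(\phi_{\pi_\chi}(w))\cdot\chi_\alpha(\rec w)^{-1}.$$
By Proposition \ref{twist}, $\eta$ does not depend on $\chi$. We must show that $\eta=1$.

\emph{The character $\eta$ depends only on the cover of $G_\SC$.} Choose a regular dominant $\lambda\in Y_{Q,n}^\SC$ and $\cN$ of rank one. As an object of $\Sat_T(\Div)$, $R_\alpha$ is the ratio of the weight lines $\lambda$ and $\lambda-\tilde\alpha^\vee$ of $\CT_B\Delta_\lambda(\cN)$. These lines are computed on the neutral component $\Gr_{G_\SC}$.

The homomorphism $y=\tilde\alpha^\vee\colon\Gm\to T$ is well-aligned and factors through $G_\SC$. So $R_\alpha=y_*R$, for an object $R\in\Sat_{\Gm}(\Div)$ which depends only on the cover of $G_\SC$. The same is true of the pulled-back cover of $F^\times$, and of its splitting $h(a)=(a,h_\alpha(a^{n_\alpha}))$. By Proposition \ref{aligned},
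$$\eta(w)=R(\phi_{\chi'}(w))\cdot\chi'(h(\rec w))^{-1},\qquad\chi'=\chi\circ y.$$
Here $R(\phi_{\chi'}(w))$ is the excursion operator for $(R,R^\vee)$ and $(w,1)$, so it involves no framing. By Proposition \ref{twist}, the right side is the same for every bounded genuine $\chi'$. This proves the claim. By Lemma \ref{plus}, we may now assume that $G=G_+$.

\emph{Weyl symmetry.} Put $\chi^s(\tilde t)=\chi(w_\alpha(1)\tilde tw_\alpha(1)^{-1})$. By \eqref{weyl}, for $y\in Y_{Q,n}$ the character $\chi^s/\chi$ takes the value $\chi_\alpha(a)^{-\langle\tilde\alpha,y\rangle}$ at $y(a)$. Hence by (L1),
$$\varphi_{\chi^s}=\tilde\alpha(\chi_\alpha\circ\rec)^{-1}\varphi_\chi.$$
On the other hand, conjugation in $\EL H$ by the reflection $s=s_\alpha$ gives
$$s(\varphi_\chi)=\tilde\alpha(R_\alpha\circ\varphi_\chi)^{-1}\varphi_\chi.$$
With \eqref{tori}, we get $\varphi_{\chi^s}=\tilde\alpha(\eta)\,s(\varphi_\chi)$.

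The principal series induced from $\pi_\chi$ and $\pi_{\chi^s}$ have a common constituent. By Proposition \ref{induction}, $\varphi_\chi$ and $\varphi_{\chi^s}$ are conjugate in $\EL H$. Both map into one maximal torus of $H_+$, so they are conjugate under the Weyl group. Thus
$$\tilde\alpha(\eta)\,s(\varphi_\chi)=v(\varphi_\chi)$$
for some Weyl element $v$ depending on $\chi$.

Twist $\chi$ by bounded unramified characters. The value of $\varphi_\chi$ at a Frobenius element then runs through a Zariski dense subset of a coset of $\tilde T^\vee$. For each $v\ne s$, the last equation cuts out a proper closed subset of this coset. So $v=s$ for some $\chi$, and $\tilde\alpha(\eta)=1$. For $G_+$, the cocharacter $\tilde\alpha$ is injective by Lemma \ref{plus}. Hence $\eta=1$.
\end{proof}

Theorem \ref{arithmetic}, Proposition \ref{theta} and \eqref{pres} prove Theorem \ref{B}. The isomorphism $\EL H\cong\EL\tilde G$ extends the identification on $\EL\tilde T$, and this determines it up to $\tilde T^\vee$-conjugacy.

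\subsection{Proof of Theorem \ref{A}}

A bounded supercuspidal representation $\sigma$ is integral. Indeed, it is defined over a finite extension of $\QQ_\ell$, and its matrix coefficients are compactly supported modulo the center, hence bounded. Fix a nonzero smooth linear form $v^\vee$. The vectors $v$ with $\langle gv,v^\vee\rangle\in\Lambda$ for all $g$ form a spanning $\Lambda$-module which contains no line. This is the required lattice.

Let $\pi$ have supercuspidal support $(\tilde M,\sigma)$, with $M$ standard. Choose an unramified character $\xi$ of $(M/M_\der)(F)$ such that $\sigma\otimes\xi^{-1}$ is bounded, and put
$$\varphi_\pi=\varphi_\xi\,\phi_{\sigma\otimes\xi^{-1}}\colon\Weil\to\EL\tilde M\hookrightarrow\EL\tilde G.$$
Properties (1)--(3) force this definition, which proves uniqueness. By Proposition \ref{twist}, it does not depend on $\xi$.

Let $(\tilde M',\sigma')$ be another standard representative of the support. Twist $\sigma$ by a variable unramified character, and $\sigma'$ by the conjugate character. The two induced representations always have the same constituents. By Proposition \ref{induction}, the two resulting parameters are conjugate whenever the twist of $\sigma$ is bounded. Such twists are Zariski dense. Conjugation-invariant functions of finitely many values of a parameter are regular in the twist, and they separate conjugacy classes of semisimple parameters. So the two parameters are always conjugate, and $\varphi_\pi$ is well-defined.

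Proposition \ref{induction} shows that a bounded $\pi$ is integral and satisfies $\varphi_\pi=\phi_\pi$. This is (1). Property (2) follows from Proposition \ref{twist}, since every smooth character is an unramified twist of a bounded one. Property (3) follows from the transitivity of supercuspidal support. Property (4) follows from \eqref{tori} and (L1).

For (5), the functor $\iota_*$ gives a homomorphism $\EL\tilde G\to\EL\tilde G_1$. It equals $\iota^\vee$ on $\tilde T^\vee$. By Proposition \ref{aligned} for the maximal tori, it sends $\varphi_{\chi_0}$ to $\varphi_{\chi_0\circ\iota}$. So it agrees with $\EL\iota$ on $\EL\tilde T$, and hence everywhere up to $\tilde T_1^\vee$-conjugacy. Proposition \ref{aligned} now gives (5) for bounded supercuspidal $\pi$, and twisting gives it for all supercuspidal $\pi$.

In general, we can choose supercuspidal supports $(\tilde M,\sigma)$ of $\pi$ and $(\tilde M_1,\sigma_1)$ of $\pi_1$ with $M_1=\iota^{-1}(M)$ and $\sigma_1\subset\iota^*\sigma$. If $G_1$ is a torus, this holds because $Z(\tilde G_1)$ acts by the same character on $\pi$ and on $\sigma$. Otherwise it follows from the exactness of Jacquet functors and the semisimplicity of $\iota^*\sigma$. So (5) follows from the supercuspidal case and (3). \qed

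\appendix

\section{Torsors, gerbes, and twisted sheaves}\label{app}

\subsection{Twisted sheaves}

Let $\cG$ be a $\mu_n$-gerbe on a small v-stack $Z$. We write $D(Z,\cG)$ for the direct factor of $\varprojlim_mD_{\text{\'et}}(\cG,\Lambda/\ell^m)$ on which $\mu_n$ acts by $\epsilon$. A trivialization of $\cG$ identifies it with the untwisted category. Tensor products add gerbes, and duality negates them.

If the gerbe on the source of a morphism is pulled back from the target, then the morphism of gerbes is a base change of the given one. So the six operations of \cite{Sc}, with base change and the projection formula, apply to twisted complexes.

On a locally spatial diamond, a $\mu_n$-gerbe is trivial \'etale locally. Hence the notion of a ULA complex makes sense for twisted complexes. The following results of \cite[\S IV.2]{FS} are \'etale local, so they carry over. All morphisms are compactifiable, representable in locally spatial diamonds, and locally of finite dimension.
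\begin{itemize}
\item[(U1)] Being ULA is v-local on the base and is preserved by proper direct image. On ULA complexes, relative duality $\mathbf D$ is an involution and commutes with base change.
\item[(U2)] If $A$ is ULA for $f$ and $A'$ is ULA for $g$, then $g^*A\otimes A'$ is ULA for $fg$, with dual $g^*\mathbf D_fA\otimes\mathbf D_gA'$.
\item[(U3)] If $A$ is ULA for $f$, then $\mathbf D_fA\otimes f^*A'\cong R\mathcal{H}om(A,f^!A')$ for all $A'$.
\end{itemize}

\subsection{Lines}

The following lemma holds whether or not $p$ divides $n$.

\begin{lemma}\label{lines}
Let $f\colon Z'\to Z$ be a morphism of small v-stacks over $\Spd C$.
\begin{enumerate}
\item If $f$ is v-locally a projection $Z\times\mathbb A^d\to Z$, then $f^*$ is an equivalence on $\mu_n$-torsors.
\item If $f$ is a $\mathbb P^1$-bundle with a section $s$, and $Z$ is connected, then every $\mu_n$-gerbe on $Z'$ is isomorphic to $f^*\cG_0+\sqrt[n]{\mathcal O(ms)}$, for some gerbe $\cG_0$ on $Z$ and some integer $m$.
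\end{enumerate}
\end{lemma}

\begin{proof}
For (1), induction and descent reduce us to $d=1$ and $Z$ strictly totally disconnected. We show that a trivialization of a torsor along the zero section extends uniquely. Uniqueness holds because the fibres are connected.

Over an algebraically closed field, the analytic affine line has only constant units, and Weierstrass products show that its Picard group is trivial. By Kummer theory, the torsor is trivial on each geometric fibre. A closed ball of any fixed radius is quasicompact and quasiseparated over $Z$. So the trivialization on such a ball spreads from a connected component of $Z$ to a neighborhood. By uniqueness, the normalized trivializations glue over $Z$ and over all radii.

For (2), $f$ is quasicompact and quasiseparated, so the stalks of $Rf_*\mu_n$ are computed on geometric fibres. For a proper variety, algebraic and analytic cohomology agree for all torsion coefficients \cite[Theorem 3.7.2]{Hu}. Hence $1$ and $c_1(\mathcal O(s))$ give an isomorphism $\mu_n\oplus\ZZ/n[-2]\cong Rf_*\mu_n$. Taking $H^2$ proves the claim.
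\end{proof}

\end{document}
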